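\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathbf G}
\newcommand{\bA}{\mathbf A}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Vector bundles do not detect Stein manifolds]{A non-Stein manifold on which every holomorphic vector bundle is acyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the converse of Cartan's Theorem B fails for locally free sheaves. We construct a non-compact complex manifold, with only constant holomorphic functions, on which the higher cohomology of every holomorphic vector bundle vanishes. We also classify the vector bundles on this manifold and show that all its reflexive sheaves are locally free. The proof uses Peter--Weyl expansions, a division condition on a maximal torus, rigidity of arithmetic groups and Hartogs extension of sheaves.
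\end{abstract}

\maketitle

\section{Introduction}

By Cartan's Theorem B and its converse, a complex manifold is Stein if and only if every coherent analytic sheaf on it is \emph{acyclic}, that is, has no cohomology in positive degree. The converse is proved with ideal sheaves of discrete sets, and these are not locally free in dimension greater than one. The $\overline\partial$-equation, however, is posed in vector bundles. In this work we decide whether its solvability in all holomorphic vector bundles forces a manifold to be Stein.

The problem goes back to Serre \cite{Ser}, who asked in 1953 whether a manifold is Stein as soon as the bundles $\Omega^p$ are acyclic; see \cite{Zha} for the history. Peternell \cite{Pet} studied this question for surfaces, and Mohan Kumar \cite{MK} and Zhang \cite{Zha} studied its algebraic analogue. We consider the form of the question with the strongest hypothesis, in which every vector bundle is acyclic.

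Positive answers are known when there are enough functions or enough bundles. A domain over a Stein manifold is Stein if $\OO$ is acyclic \cite{Lau,Siu67}. V\^aj\^aitu \cite{Vaj} proved the same for holomorphically spreadable spaces, assuming only that the higher cohomology of $\OO$ is finite-dimensional. If every coherent sheaf is a quotient of a vector bundle, then acyclicity passes from vector bundles to coherent sheaves by dimension shifting. Our main result shows that some such assumption is necessary.

\begin{thm}\label{thm:main}
There is a connected, non-compact complex manifold $X$ with $\OO(X)=\C$ such that
\[
H^q(X,E)=0\qquad\text{for every holomorphic vector bundle $E$ on $X$ and every $q\ge1$.}
\]
In particular, $X$ is not Stein.
\end{thm}

Thus no vanishing condition on vector bundles, Serre's condition included, characterizes Stein manifolds. For the proof we have to control all the vector bundles on $X$, and we determine them completely. Throughout, we set
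\[
n=1200,\qquad G=\SL_n(\C),\qquad \GG=G^4 .
\]

\begin{thm}\label{thm:class}
The manifold $X$ has dimension $4(n^2-1)$ and trivial tangent bundle. Every reflexive coherent sheaf on $X$ is locally free. The category of holomorphic vector bundles on $X$ is equivalent to the category of finite-dimensional antiholomorphic representations of $\GG$.
\end{thm}

So all reflexive sheaves on $X$ are acyclic. This cannot be improved to torsion-free sheaves, because ideal sheaves detect Stein manifolds. We have not tried to minimize the dimension, and the method gives no information in low dimensions.

Section \ref{sec:group} introduces an arithmetic group $\Gamma\subset G$ and outlines the argument. In Section \ref{sec:fourier} we build a complex with fundamental group $\Gamma$ that is acyclic for the coefficients $\OO(G)\otimes V$. Section \ref{sec:base} turns it into a real manifold $L$ covered by local circle actions. Section \ref{sec:ext} contains the extension results for sheaves. In Section \ref{sec:semi} we construct $X$ over $L$ and compare the two. The theorems are proved in Section \ref{sec:proof}.

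\section{The holonomy group}\label{sec:group}

A \emph{representation} is always complex and finite-dimensional, and representations of $G$ and $\GG$ are continuous. The latter are sums of tensor products of a holomorphic and an antiholomorphic representation. We give them inner products for which the conjugate transpose $g^*$ acts as the adjoint of $g$.

\subsection{An arithmetic group}
Let $\mathcal D$ be the central division algebra over $\Q(\sqrt{-1})$ with invariants $\pm1/16$ at the two places over $5$, invariants $\pm 1/75$ at the two places over $13$, and no other ramification. It has degree $n$, and none of its completions is a division algebra. By \cite[\S21, Theorem 2]{Mum} it has a positive involution of the second kind. Hence we can identify $\mathcal D\otimes_\Q\R$ with $M_n(\C)$ so that $\mathcal D^*=\mathcal D$. Fix an order $\mathfrak o\subset\mathcal D$ and put
\[
\Gamma=\SL_1(\mathcal D)\subset G,\qquad \Gamma_j=\SL_1(\mathfrak o[1/j!])\quad(j\ge1),\qquad \Pi=\Gamma^4\subset\GG .
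\]
Then $\Gamma^*=\Gamma=\bigcup_j\Gamma_j$. We use the following known facts.

\begin{enumerate}
\item[(F1)] $\Gamma$ is dense in $G$, and $\Gamma_1$ is a cocompact lattice commensurated by $\Gamma$ \cite{PR}.
\item[(F2)] $\Gamma_j$ is finitely presented and of type $FP_\infty$. It acts on a contractible complex (a product of buildings) with finitely many orbits of cells, and the stabilizers are cocompact lattices in $G$ \cite{BS}.
\item[(F3)] For every representation $W$ of $G$ we have $H^0(\Gamma_j,W)=W^G$ and $H^1(\Gamma_j,W)=H^2(\Gamma_j,W)=0$. Indeed, $H^q(\Gamma_j,W)=H^q(\mathrm{SU}(n),\C)\otimes W^G$ for $q<n-1$ \cite[Chapters VII and XIII]{BW}.
\item[(F4)] Every representation of $\Gamma$ extends to $G$. By superrigidity \cite[Chapter VIII, Theorem (B)]{Mar}, this holds up to a commuting representation with finite image. Since no completion of $\mathcal D$ is a division algebra, $\Gamma$ has no non-trivial finite quotient \cite{Seg,SS}.
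\end{enumerate}

By (F1) and (F4), every representation of $\Pi$ extends to $\GG$. It is therefore a sum of representations $V_1\boxtimes\dots\boxtimes V_4$.

\subsection{The division condition}

\begin{lem}\label{lem:dc}
There are a maximal torus $T\subset G$ and an element $t\in\Gamma\cap T$, outside the maximal compact subgroup $T_c\subset T$, with the following property. For every algebraic number $c\ne0$, at most one holomorphic character $\eta$ of $T$ satisfies $c\,\eta(t)=1$, and there are $C,\rho>0$ such that all other characters satisfy
\begin{equation}\label{eq:dc}
|c\,\eta(t)-1|\ge C(1+|\eta|)^{-\rho}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal K\subset\mathcal D$ be a maximal subfield, with embeddings $\iota_1,\dots,\iota_n$ into $\C$ over $\Q(\sqrt{-1})$. Let $\mathfrak p$ be a prime of $\Q(\sqrt{-1})$ that splits completely in the Galois closure of $\mathcal K$. By weak approximation, there is $a\in\mathcal K^\times$ with non-zero valuation at exactly one prime over $\mathfrak p$, and such that the $|\iota_l(a)|$ are not all equal.

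For each $l$ there is a prime of the Galois closure at which $\iota_l(a)$ is the only conjugate with non-zero valuation. Hence the eigenvalues $\iota_l(a)$ of $a$ are multiplicatively independent. Let $T$ be the centralizer of $a$ in $G$, and let $t=a^n/\det a$. Then $t\notin T_c$ and $\eta\mapsto\eta(t)$ is injective. The bound \eqref{eq:dc} is Baker's lower bound for linear forms in logarithms of algebraic numbers \cite[Theorem 3.1]{Bak}.
\end{proof}

We fix $t$, $T$ and a one-parameter subgroup $(t^r)_{r\in\R}$ of $T$ with $t^1=t$.

\subsection{Overview of the main arguments}
The manifold $X$ is locally modelled on $\GG$, with transition maps in $\Pi$. We obtain it as a transversal to the horizontal foliation of a flat $\GG$-bundle over a real manifold $L$ with $\pi_1(L)=\Pi$.

We choose the transversal so that its pieces are pseudoconcave. Every vector bundle on $X$ then extends to a $\Pi$-equivariant bundle on $\GG$, and such bundles come from representations $V$ of $\Pi$. We also arrange that each piece is invariant under a compact torus $T_c\,t^\R/t^\Z$ in at least one factor of $\GG$. By \eqref{eq:dc}, the cohomology of $X$ is then the cohomology of $L$ with coefficients in the local system $\OO(\GG)\otimes V$.

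It remains to find an $L$ that is acyclic for these local systems and is covered by circle actions whose orbits have holonomy $t$. These two demands conflict, because a circle action confines the holonomy to the centralizer of $t$. This is why we use several factors: the holonomy can be large in one factor while a circle acts in another.

\section{Fourier transform}\label{sec:fourier}

Let $V$ be a representation of $G$, and let $\Gamma$ act on $\OO(G)\otimes V$ by $(\gamma f)(g)=\gamma f(\gamma^{-1}g)$. Let $V_\lambda$ be the irreducible holomorphic representation of highest weight $\lambda$, and put $W_\lambda=V_\lambda^*\otimes V$. The Peter--Weyl expansion on $\mathrm{SU}(n)$ identifies $\OO(G)\otimes V$ with the Fr\'echet space of families
\[
f_\lambda\in W_\lambda\otimes V_\lambda,\qquad \sup_\lambda R^{|\lambda|}\|f_\lambda\|<\infty\quad\text{for all }R>0;
\]
see \cite{Las}. Here $\Gamma$ acts on the factors $W_\lambda$. The same description holds on $\GG$. For cocompact lattices, Akhiezer \cite{Akh} computed the cohomology of $\OO(G)$ in terms of the representations $V_\lambda$.

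The action of $\C\Gamma$ factors through a $*$-homomorphism to the algebra
\[
A=A_V=\Big\{(a_\lambda)\in\prod_\lambda\operatorname{End}W_\lambda \;:\; \|a_\lambda\|\le C^{1+|\lambda|}\text{ for some }C\Big\}.
\]
Let $p\in A$ be the family of orthogonal projections onto the spaces $W_\lambda^G$.

We call a finite matrix $d$ over $A$ \emph{regular} if the non-zero singular values of $d_\lambda$ are at least $C^{-1-|\lambda|}$ for some $C$. The Moore--Penrose inverses of the $d_\lambda$ then form a matrix over $A$. View $d$ as a map of free left $A$-modules. If $d$ is regular, its source is $\ker d\oplus\im d^*$, its target is $\im d\oplus\ker d^*$, and $d\circ d^*$ is an automorphism of $\im d$. A map with projective cokernel is regular, because $dsd=d$ for some matrix $s$ over $A$.

For a space $Y$ with a $\Gamma$-covering $\widetilde Y$, we write $C_\bullet(Y;A)=A\otimes_{\Z\Gamma}C_\bullet(\widetilde Y)$. Let $\gamma_1,\dots,\gamma_k$ generate $\Gamma_1$, and put
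\[
\Delta=\sum_l(\gamma_l-1)^*(\gamma_l-1)\in\Z\Gamma .
\]

\begin{lem}\label{lem:A}
For every $j\geq 1$ we have $H_0(\Gamma_j;A)=A/A(1-p)\cong Ap$ and $H_1(\Gamma_j;A)=H_2(\Gamma_j;A)=0$. Right multiplication by $\Delta$ is zero on $Ap$ and bijective on $A(1-p)$.
\end{lem}

\begin{proof}
Let $\Lambda\subset G$ be a cocompact lattice and $V'$ a representation of $\Lambda$. Since $G$ is Stein, $H^q(\Lambda,\OO(G)\otimes V')$ is the cohomology of a flat bundle on the compact complex manifold $\Lambda\backslash G$, so it is finite-dimensional. By (F2) and the equivariant spectral sequence, $H^q(\Gamma_j,\OO(G)\otimes V)$ is finite-dimensional. Take a resolution of $\Z$ by finitely generated free $\Z\Gamma_j$-modules. Each of its differentials $d$ then has closed range on cochains with values in $\OO(G)\otimes V$.

We deduce that $d$ is regular by a lacunary series argument, as in \cite{GW} and \cite[Section 7]{JJNW}. If it were not, there would be distinct weights $\lambda_\nu$ and unit vectors $w_\nu\perp\ker d_{\lambda_\nu}$ with $\|dw_\nu\|\le\nu^{-1-|\lambda_\nu|}$. Choose unit vectors $v_\nu\in V_{\lambda_\nu}$. The series $\sum dw_\nu\otimes v_\nu$ converges, and its partial sums lie in the range of $d$. A preimage of the sum would have a coefficient of norm at least $1$ at every $\lambda_\nu$, which is impossible.

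It follows that $H_q(\Gamma_j;A)$ is the image of the family of harmonic projections of the complexes computing $H^q(\Gamma_j,W_\lambda)$. The first assertion now follows from (F3). The second follows from the regularity of the first differential $(\gamma_l-1)_l$ for $\Gamma_1$.
\end{proof}

\begin{prp}\label{prp:Y}
There is a countable three-dimensional CW complex $Y$ with $\pi_1(Y)=\Gamma$ such that, for every $V$, we have $H_0(Y;A)\cong Ap$ and $H_q(Y;A)=0$ for $q\ge1$.
\end{prp}

\begin{proof}
Let $Y_0$ be a point. Choose finite two-complexes $Y_1\subset Y_2\subset\cdots$ with the single vertex $Y_0$ and with $\pi_1(Y_j)=\Gamma_j$. Let $\partial_j\colon D^2_j\to D^1_j$ be the cellular complex of $(\widetilde Y_j,\widetilde Y_{j-1})$ over $\Z\Gamma$.

The module $H_2(\widetilde Y_j)$ consists of spherical classes and is finitely generated by (F2). Choose a surjection $\sigma_j\colon D^3_j\to H_2(\widetilde Y_j)$ from a finitely generated free module. Let $\delta_j\colon D_j^3\to D_j^2$ be its composite with the natural projection. The adjoints $\partial_j^*$ and $\delta_j^*$ are again matrices over $\Z\Gamma$.

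Now tensor with $A$. By Lemma \ref{lem:A}, $H_1(Y_j;A)=0$ and $\sigma_j$ maps onto $H_2(Y_j;A)$. Hence the sequence
\[
0\to H_2(Y_{j-1};A)\to H_2(Y_j;A)\to\ker\partial_j\to0
\]
is exact, and $\im\delta_j=\ker\partial_j$. The cokernel of $\partial_j$ is $A(1-p)$ for $j=1$ and zero for $j>1$. So $\partial_j$ is regular. The cokernel $\im\partial_j$ of $\delta_j$ is then projective, so $\delta_j$ is regular too. Therefore
\begin{equation}\label{eq:diag}
(\delta_j\delta_j^*,\partial_j)\colon A\otimes D^2_j\to\ker\partial_j\oplus\im\partial_j\quad\text{is bijective.}
\end{equation}

We enlarge $\bigcup Y_j$ in two steps, which do not depend on $V$. First, for each $j$, wedge on two-spheres generating copies of $D^1_j$ indexed by $l\ge0$. Write $e_l$ for the $l$-th copy of $e\in D_j^1$. For $e$ in a basis and $l\ge0$, attach a three-cell along $e_l-(\partial_j\partial_j^*e)_{l+1}$. Over $A$ this creates no $H_3$. It adds to $H_2$ the direct limit of $A\otimes D^1_j$ under $\partial_j\partial_j^*$, which is the copy $(\im\partial_j)_0$.

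Second, for $e$ in a basis of $D^2_j$, attach a three-cell along $\sigma_j\delta_j^*e+(\partial_je)_0$. The boundary map from these cells to $H_2$ is triangular with respect to $j$, with diagonal terms \eqref{eq:diag}. Hence it is bijective.
\end{proof}

\section{The base manifold}\label{sec:base}

Replace $Y$ by a homotopy equivalent locally finite four-dimensional polyhedron, using the telescope of a finite exhaustion. Embed it properly in $\R^9$, and let $M$ be an open regular neighbourhood. After a diffeomorphism of $\R^9=\C\times\R^7$, the set $M$ contains a solid torus
\[
F=\{x=(z,y):(|z|-1)^2+|y|^2<\varepsilon^2\},\qquad 0<\varepsilon<1,
\]
whose core represents $t$. Triangulate $M$ so that the base point $*\in F$ is a vertex whose open star lies in $F$.

\begin{prp}\label{prp:L}
There are a connected open set $L\subset\R^{23}\times M^4$ and open sets $O_1,\dots,O_4$, whose union is the projection of $L$ to $\R^{23}$, with the following properties.
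\begin{enumerate}
\item[(a)] If $(s,x)\in L$ and $s\in O_i$, then $x_i\in F$, and the point stays in $L$ when $x_i$ is replaced by any point of $F$.
\item[(b)] The map $\pi_1(L)\to\pi_1(M^4)=\Pi$ is an isomorphism.
\item[(c)] For every representation $V$ of $\Pi$, the local system $\OO(\GG)\otimes V$ on $L$ is acyclic.
\end{enumerate}
\end{prp}

\begin{proof}
A \emph{labelling} of a simplicial complex $B$ assigns to each simplex $\sigma$ non-empty open sets $U_1(\sigma),\dots,U_4(\sigma)\subset M$, with $U_i(\sigma)\subset U_i(\tau)$ whenever $\tau$ is a face of $\sigma$. Put $U(\sigma)=\prod_iU_i(\sigma)$. Let $|B|$ be the space glued from the products $\sigma\times U(\sigma)$; it maps to $M^4$. We require:
\begin{equation}\label{eq:E}
\text{for each $\sigma$ there is an $i$ such that $U_i(\tau)=F$ for all faces $\tau\subseteq\sigma$.}
\end{equation}
We shall prescribe labels on vertices and put $U_i(\sigma)=\bigcap_{v\in\sigma}U_i(v)$.

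The construction will not depend on $V$. To check (c) we may take $V=V_1\boxtimes\dots\boxtimes V_4$. Put $A_i=A_{V_i}$ and $P_i=A_ip$, and let $\bA=A_1\otimes\dots\otimes A_4$ be the algebraic tensor product over $\C$. It suffices to prove that
\begin{equation}\label{eq:goal}
H_\bullet(L;\bA)=P_1\otimes\dots\otimes P_4,\quad\text{concentrated in degree }0.
\end{equation}
Indeed, $C_\bullet(L;\bA)$ is then a free resolution of a projective module. The cohomology in (c) is obtained from it by applying $\Hom_\bA(\,\cdot\,,\OO(\GG)\otimes V)$.

\smallskip
\emph{Step 1: the fundamental group.} Take the boundary of a tetrahedron, and let $o_i$ be the centre of its $i$-th face. For $\nu\ge0$, let $i(\nu)\in\{1,2,3,4\}$ be congruent to $\nu$ modulo $4$, and wedge on a two-sphere $\Sigma_\nu$ at $o_{i(\nu)}$. Call the result $N$. Let $N_i$ be the $i$-th face together with the spheres attached to it. Triangulate $N$ so that the $N_i$ are full subcomplexes and no simplex meets all four.

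Let $B'=N\times[0,1]$, with a product triangulation. Put $U_i(v)=M$ for vertices $v\in N_i\times\{0\}$, and $U_i(v)=F$ otherwise. Then \eqref{eq:E} holds.

The space $|B'|$ deformation retracts onto its part over $N\times\{0\}$. Up to homotopy, the $\Gamma$-coverings of $M$ and $F$ are a point and the discrete set $\Gamma/\langle t\rangle$. Hence the $\Pi$-covering of $|B'|$ is equivalent to the two-skeleton of the join of four copies of $\Gamma/\langle t\rangle$, with two-spheres wedged on. This is simply connected, so $\pi_1|B'|=\Pi$.

\smallskip
\emph{Step 2: the homology of $|B'|$.} We use the usual splitting for polyhedral products, cf.\ \cite{BBCG}. The augmentation to $P_i$ is split by the base point. So
\[
C_\bullet(F;A_i)=P_i\oplus I_i\ \subset\ C_\bullet(M;A_i)=P_i\oplus I_i',
\]
and $I_i'$ is acyclic by Proposition \ref{prp:Y}. The homology of $|B'|$ is computed by the total complex $\bigoplus_\sigma\sigma\otimes\bigotimes_iC_\bullet(U_i(\sigma);A_i)$. This complex splits according to the set $S\subset\{1,2,3,4\}$ of factors in which we take $I_i$ or $I'_i$. In the summand $S$, the part over $N_S\times\{0\}$ is acyclic, where $N_S=\bigcup_{i\in S}N_i$. Hence
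\[
H_\bullet(|B'|;\bA)=\bigoplus_SH_\bullet(N,N_S;\C)\otimes K_S,\qquad K_S=\bigotimes_{i\in S}H_\bullet(I_i)\otimes\bigotimes_{i\notin S}P_i .
\]
Let $\xi_0\in H_2(N)$ be the class of the boundary of the tetrahedron, and put $\xi_{\nu+1}=\xi_\nu-[\Sigma_\nu]$. The $\xi_\nu$ form a basis of $H_2(N)$.

If $S=\{1,2,3,4\}$, then $N_S=N$. For any other non-empty $S$, the set $N_S$ is a disc with spheres wedged on. The relative homology is then the quotient of $H_2(N)$ by the relations $\xi_\nu=\xi_{\nu+1}$ for $i(\nu)\in S$. In every case, apart from $H_0(N)$ for $S=\emptyset$, the space $H_\bullet(N,N_S;\C)$ has basis $\{\xi_\nu:i(\nu)\notin S\}$. Summing over $S$ gives
\begin{equation}\label{eq:B'}
H_\bullet(|B'|;\bA)=\bigotimes_iP_i\ \oplus\ \bigoplus_{\nu\ge0}\Big(\xi_\nu\otimes P_{i(\nu)}\otimes\bigotimes_{j\ne i(\nu)}H_\bullet(F;A_j)\Big).
\end{equation}

\smallskip
\emph{Step 3: removing the second summand.} For each $i$, take a wedge of two-spheres $\Sigma'_\nu$, indexed by the $\nu$ with $i(\nu)=i$. Let $R_i^0$ consist of $M$, this wedge, and an interval joining $*$ to the wedge point. Form $R_i$ from $R_i^0$ by wedging on two-spheres $y_{\nu,l}$ for $l\ge1$ and attaching three-cells $c_{\nu,l}$ for $l\ge0$, with
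\[
\partial c_{\nu,0}=[\Sigma'_\nu]+\Delta y_{\nu,1},\qquad \partial c_{\nu,l}=y_{\nu,l}-\Delta y_{\nu,l+1}\quad(l\ge1).
\]
Over $A_i$, the cells with $l\ge1$ have injective boundary map. By Lemma \ref{lem:A}, its cokernel in the span of the $y_{\nu,l}$ is $\bigoplus_\nu A_i(1-p)y_{\nu,1}$. It follows that
\begin{equation}\label{eq:R}
H_\bullet(R_i,R_i^0;A_i)=\bigoplus_{i(\nu)=i}P_i\,c_{\nu,0},\qquad \partial(ap\,c_{\nu,0})=ap\,[\Sigma'_\nu].
\end{equation}

There is a retraction $\varphi_i\colon R_i\to M$ that sends the interval and all the spheres to $*$. Define $f_i\colon R_i^0\to B'$ by sending $M$ to $(o_i,0)$, the interval to $\{o_i\}\times[0,1]$, and $\Sigma'_\nu$ into $N\times\{1\}$ with class $\xi_\nu$. We may take $R_i$, $\varphi_i$ and $f_i$ to be simplicial.

Let $B$ be obtained by joining each $R_i$ to $B'$ through the simplicial mapping cylinder of $f_i$. For a vertex $v\in R_i$, let $U_i(v)$ be the open star of $\varphi_i(v)$, and let $U_j(v)=F$ for $j\ne i$. The new simplices satisfy \eqref{eq:E} with any index $j\ne i$.

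If $\sigma$ meets $R_i$, then $U_i(\sigma)$ is the open star of $\varphi_i(\sigma\cap R_i)$, which is contractible. Hence $|B|$ is homotopy equivalent, compatibly with the maps to $M^4$, to the space obtained from $|B'|$ by attaching each $F^3\times R_i$ along $F^3\times R_i^0$. The attaching map is $f_i$ in the base and $\varphi_i$ in the $i$-th factor. By \eqref{eq:R} and the K\"unneth formula, the boundary map of the pair $(|B|,|B'|)$ is an isomorphism onto the second summand of \eqref{eq:B'}. So $|B|$ has the homology \eqref{eq:goal}. Only cells of dimension at least two were attached, so $\pi_1|B|\to\Pi$ is still an isomorphism.

\smallskip
\emph{Step 4: thickening.} The complex $B$ is countable and of dimension $10$. Exhaust it by finite complexes $B^{(l)}$ and replace it by $\bigcup_lB^{(l)}\times[l,\infty)$. This is locally finite and of dimension $11$. After subdivision it is therefore a subcomplex of a triangulation of $\R^{23}$. Label each new simplex by the smallest old simplex containing its image. This preserves \eqref{eq:E} and the homotopy type of $|B|$ over $M^4$.

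Let $O(\sigma)$ be the open star of the barycentre of $\sigma$ in the barycentric subdivision of $\R^{23}$, and put
\[
L=\bigcup_{\sigma\in B}O(\sigma)\times U(\sigma).
\]
An intersection of sets $O(\sigma)$ is contractible if the simplices form a chain, and empty otherwise. So $L$ and $|B|$ are both equivalent to the homotopy colimit of the $U(\sigma)$. This gives (b) and \eqref{eq:goal}.

The fibre of $L$ over $s$ is $U(\sigma(s))$, where $\sigma(s)$ is the smallest simplex with $s\in O(\sigma(s))$. Let $O_i$ be the set of $s$ such that $U_i=F$ on all faces of $\sigma(s)$. It is open, because $\sigma(s')\subseteq\sigma(s)$ for $s'$ near $s$. The $O_i$ cover the projection of $L$ by \eqref{eq:E}, and (a) holds.
\end{proof}

\section{Extension of sheaves}\label{sec:ext}

We call a local biholomorphism $W'\to W$ a \emph{Hartogs map} if pull-back is an equivalence between the categories of reflexive coherent sheaves on $W$ and on $W'$. Let $\|\cdot\|$ be the maximum norm on $\C^3$. We use the following case of Siu's extension theorem for ring domains \cite{Siu69}; see also \cite[Chapter 7]{Siu74}. Its gap-sheaf hypothesis says here that sections extend across analytic sets of codimension two, which holds for reflexive sheaves.

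\begin{thm}\label{thm:siu}
Let $Z$ be a polydisc and $0\le r<r'$. Then the inclusion of $Z\times\{r<\|z\|<r'\}$ in $Z\times\{\|z\|<r'\}$ is a Hartogs map.
\end{thm}

\begin{lem}\label{lem:shell}
Let $Z$ be a complex manifold, and let $f\colon Z\to\R$ and $z_0\colon Z\to\C^3$ be continuous. Put $\varphi(\zeta,z)=f(\zeta)+\|z-z_0(\zeta)\|$ on $Z\times\C^3$. For $-\infty<c<c'\le\infty$, the inclusion $\{c<\varphi<c'\}\subset\{\varphi<c'\}$ is a Hartogs map.
\end{lem}

\begin{proof}
Sheaves and morphisms glue, so we may take $Z$ to be a small polydisc around a point $\zeta_0$. We may assume that $f(\zeta_0)\le c$ and $z_0(\zeta_0)=0$. Choose $c-f(\zeta_0)<r<r'<c'-f(\zeta_0)$. For small $Z$, the set $W=Z\times\{\|z\|<r'\}$ lies in $\{\varphi<c'\}$, the hole $\{\varphi\le c\}$ lies in $\{\|z\|<r\}$, and $\|z_0\|<(r'-r)/4$.

We must show that $W'=W\cap\{\varphi>c\}\subset W$ is a Hartogs map. By Theorem \ref{thm:siu} this holds for $W''=W\cap\{\|z\|>r\}$. So it suffices to show that sections of a reflexive sheaf $\mathcal H$ on $W'$ extend uniquely from $W''$ to $W'$.

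For $\zeta\in Z$ and small $\epsilon>0$, there is a polydisc $Z'$ around $\zeta$ such that
\[
Z'\times\{c-f(\zeta)+\epsilon<\|z-z_0(\zeta)\|<(r+r')/2\}\subset W' .
\]
The outer rim of this set lies in $W''$. By Theorem \ref{thm:siu}, $\mathcal H$ extends across its hole, if it has one. By the same theorem, sections then extend from the rim to the whole set. These sets and $W''$ cover $W'$, and the extensions agree by the identity theorem.
\end{proof}

Let $\log|\cdot|\colon T\to\mathfrak a\cong\R^{n-1}$ be the quotient by $T_c$. The Iwasawa decomposition gives a continuous map $a\colon G\to\mathfrak a$ with $a(\tau g)=\log|\tau|+a(g)$ for $\tau\in T$. Since $n-1\ge13\cdot92$, there is a surjective real linear map
\[
(w_\alpha,y_\alpha,y'_\alpha)_{0\le\alpha\le91}\colon\mathfrak a\to(\R\times\C^3\times\C^3)^{92}
\]
such that $w_0(\log|t|)=1$ and all other components vanish on $\log|t|$. Define
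\[
u=(u_\alpha)\colon G\to\R^{92},\qquad u_\alpha=(w_\alpha+\|y_\alpha\|-\|y'_\alpha\|)\circ a .
\]
The underlying map $\mathfrak a\to\R^{92}$ is topologically a product, with Euclidean fibres. Write $u=(h,\beta)$ with $h=u_0$. Then
\begin{equation}\label{eq:equiv}
h(\tau t^rg)=h(g)+r,\qquad\beta(\tau t^rg)=\beta(g)\qquad(\tau\in T_c,\ r\in\R).
\end{equation}
Let $\bu\colon\GG\to\R^{368}$ be the product of four copies of $u$.

\begin{prp}\label{prp:box}
If $Q\subset\R^{368}$ is a product of non-empty open intervals, then $\bu^{-1}(Q)\subset\GG$ is a Hartogs map.
\end{prp}

\begin{proof}
We remove the inequalities defining $\bu^{-1}(Q)$ one at a time. Consider $c<u_\alpha<c'$ in one factor. Let $J\colon\C^3\to\mathfrak a$ be real linear, with $y_\alpha\circ J=\mathrm{id}$ and all other components zero. It is the real part of a complex linear map $\widehat J\colon\C^3\to\mathfrak a\otimes\C=\operatorname{Lie}T$.

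Let $z\in\C^3$ act on the given factor by left multiplication with $\exp\widehat Jz$. This holomorphic action adds $z$ to $y_\alpha\circ a$, so it is free and proper. It preserves all the other components of $\bu$. In a local trivialization of the resulting principal $\C^3$-bundle, $u_\alpha$ has the form $\varphi$ of Lemma \ref{lem:shell}. So we may drop the inequality $c<u_\alpha$. The same argument with $y_\alpha'$ and $-u_\alpha$ removes $u_\alpha<c'$.
\end{proof}

\begin{lem}\label{lem:mono}
Let $f\colon W\to\GG$ be a local biholomorphism, and let $\varpi\colon W\to\Xi$ be a continuous map to a connected, simply connected manifold. Suppose that $\Xi$ has a basis of connected open sets $U$ such that $f|_{\varpi^{-1}(U)}$ is a Hartogs map. Then $f$ is a Hartogs map.
\end{lem}

\begin{proof}
For reflexive sheaves $\EE,\EE'$ on $\GG$, the sheaf $\varpi_*\mathcal Hom(f^*\EE,f^*\EE')$ is constant with value $\Hom(\EE,\EE')$. So $f^*$ is fully faithful.

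Let $\mathcal F$ be reflexive on $W$. Choose $\EE$ with $\mathcal F\cong f^*\EE$ over one basic open set. The isomorphisms $f^*\EE\to\mathcal F$ over the sets $\varpi^{-1}(U)$ form a sheaf on $\Xi$. Its restriction maps between basic open sets are bijective, so it is locally constant. It has a non-empty stalk, and hence a global section.
\end{proof}

\section{Semilocal structure}\label{sec:semi}

\subsection{The manifold $X$}
Choose a smooth partition of unity $(\chi_i)$ on $\bigcup O_i$ with $\operatorname{supp}\chi_i\subset O_i$. Choose smooth functions $\psi_i$ on $\bigcup O_i$ with values in $[0,1]$, supported in $O_i$ and equal to $1$ near $\operatorname{supp}\chi_i$. We regard these as functions on $L$. Split $\beta$ as
\[
\beta=(\beta_0,\beta_1,\dots,\beta_4,\beta_1',\dots,\beta_4')\in\R^{23}\times(\R^9)^4\times(\R^8)^4 .
\]
For $x=(z,y)\in F$, put $\bar x=(|z|,y)\in\R^8$. Let $\widetilde F\subset\widetilde M$ be the lift of $F$ through the base point; its stabilizer is $\langle t\rangle$. On $\widetilde F$ write $z=|z|\exp(2\pi\sqrt{-1}\,r)$, so that $t$ adds $1$ to $r$.

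On $\widetilde L\times\GG$, consider the following family of one-forms on $\widetilde L$, depending continuously on $g=(g_1,\dots,g_4)$:
\begin{align*}
\Phi={}&\sum_i\chi_i\,\langle\beta_0(g_i)-s,ds\rangle+\sum_j\psi_j\,(h(g_j)-r_j)\,dr_j\\
&+\sum_{i,j}\chi_i\Big((1-\psi_j)\langle\beta_j(g_i)-x_j,dx_j\rangle+\psi_j\langle\beta'_j(g_i)-\bar x_j,d\bar x_j\rangle\Big).
\end{align*}
The terms involving $g_i$ are supported over $O_i$. We evaluate them after moving the $i$-th coordinate of the point of $\widetilde L$ into $\widetilde F$ by the diagonal action of $\Pi$. This is possible by Proposition \ref{prp:L}(a), and the result is independent of choices by \eqref{eq:equiv}. So $\Phi$ is well defined and $\Pi$-invariant.

At a zero of $\Phi$, its derivative $\nabla\Phi$ along $\widetilde L$ is an intrinsic bilinear form. Put
\begin{equation}\label{eq:X}
\widetilde X=\{\Phi=0,\ \nabla\Phi(v,v)<0\text{ for all }v\ne0\}\subset\widetilde L\times\GG,\qquad X=\Pi\backslash\widetilde X .
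\end{equation}
Let $\pi\colon X\to L$ be the projection.

We describe $X$ over small pieces of $L$. Given $(s,x)\in L$, put
\[
S=\{j:s\in\operatorname{supp}\psi_j\},\qquad S_0=\{i:s\in\operatorname{supp}\chi_i\},\qquad\emptyset\ne S_0\subset S .
\]
A \emph{tube} around $(s,x)$ is a set $D=D_0\times D_1\times\dots\times D_4\subset L$ of the following form.
\begin{itemize}
\item $D_0$ is a ball around $s$. It lies in $O_j$ for $j\in S$, and in $\{\psi_i=1\}$ for $i\in S_0$. It misses $\operatorname{supp}\psi_j$ for $j\notin S$, and $\operatorname{supp}\chi_i$ for $i\notin S_0$.
\item For $j\notin S$, $D_j$ is a ball around $x_j$. For $j\in S$, it is the solid torus over a ball around $\bar x_j$.
\end{itemize}
Let $\widetilde D\subset\widetilde L$ be a lift of $D$ whose $j$-th factor lies in $\widetilde F$ for $j\in S$. It is contractible, with stabilizer $\Lambda=\langle t\rangle^S$. On $\widetilde D\times\GG$ we have
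\[
\Phi=\sum_{k=1}^{368}c_k\,(\bu_k(g)-\theta_k)\,d\theta_k ,
\]
where $c_k\ge0$ and $\theta_k$ are smooth functions on $\widetilde D$. The form
\[
\sum_kc_k\,d\theta_k^2=|ds|^2+\sum_j\big((1-\psi_j)|dx_j|^2+\psi_j(|d\bar x_j|^2+dr_j^2)\big)
\]
is positive definite.

Treat $\bu$ as an independent variable, and let $\Xi\subset\widetilde D\times\R^{368}$ be defined by the conditions in \eqref{eq:X}. By the implicit function theorem, $\Xi\to\R^{368}$ is a local diffeomorphism. Both $\Phi$ and $\nabla\Phi$ are affine in $\bu$. So the fibre of $\Xi$ over $\ell\in\widetilde D$ is convex, and it contains $\theta(\ell)$. Hence $\Xi$ is contractible, and so is its part over any ball in $\widetilde D$.

The part of $\widetilde X$ over $\widetilde D$ is the fibre product $\Xi\times_{\R^{368}}\GG$. Therefore the projection $\widetilde X\to\GG$ is a $\Pi$-equivariant local homeomorphism. We use it to pull back the complex structure. Since $\Pi$ acts freely and properly on $\widetilde L$, the quotient $X$ is a Hausdorff, second countable complex manifold.

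\begin{prp}\label{prp:refl}
Pull-back identifies $\Pi$-equivariant reflexive sheaves on $\GG$ with reflexive sheaves on $X$.
\end{prp}

\begin{proof}
Let $U\subset\widetilde D$ be a ball. The part of $\Xi$ over $U$ has a basis of open sets that map homeomorphically onto products of intervals. By Proposition \ref{prp:box} and Lemma \ref{lem:mono}, the part of $\widetilde X$ over $U$ maps to $\GG$ by a Hartogs map.

The $\Pi$-translates of such balls form a basis of $\widetilde L$, which is simply connected by Proposition \ref{prp:L}(b). By Lemma \ref{lem:mono} again, $\widetilde X\to\GG$ is a Hartogs map. It is equivariant, and the assertion follows.
\end{proof}

\subsection{Cohomology of flat bundles}
For a representation $V$ of $\Pi$, let $E_V$ be the flat bundle on $X$ that corresponds to $\OO_\GG\otimes V$. We use the same symbol on other quotients. The Fourier argument in the next proof is standard for toroidal groups \cite{Vog,Kaz}. Along the maximal tori of a compact group it appears in \cite[Section 5]{JJNW}.

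\begin{prp}\label{prp:comp}
For all $q$ we have $H^q(L,\OO(\GG)\otimes V)\cong H^q(X,E_V)$.
\end{prp}

\begin{proof}
Pull-back of functions maps the local system $\OO(\GG)\otimes V$ to $\pi_*E_V$. Let $\overline L$ be the quotient of $L$ in which the circles $\{\bar x_j=\text{const}\}$ are collapsed over $\operatorname{supp}\psi_j$, for each $j$. Tubes are saturated, and their images form neighbourhood bases in $\overline L$. By the Leray spectral sequences over $\overline L$, it suffices to prove that the induced map on cohomology is bijective over each tube $D$.

Put $W=\pi^{-1}(D)$ and $\Omega=\Lambda\backslash\GG$. Since $\widetilde D$ is contractible and $\GG$ is Stein,
\[
H^q(D,\OO(\GG)\otimes V)=H^q(\Lambda,\OO(\GG)\otimes V)=H^q(\Omega,E_V).
\]
We must show that the local biholomorphism $W\to\Omega$ induces an isomorphism on the cohomology of $E_V$.

The compact torus $\T=(T_c\times\R/\Z)^{S_0}$ acts freely on $\Omega$ by $g_i\mapsto\tau_it^{\rho_i}g_i$. It acts on $W$ by the same formula together with $r_i\mapsto r_i+\rho_i$. This preserves $\Phi$, by \eqref{eq:equiv} and because $\psi_i=1$ on $D$ for $i\in S_0$. Thus $W/\T\to\Omega/\T$ is a local homeomorphism, and $W$ is the pull-back of $\varpi\colon\Omega\to\Omega/\T$. Let
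\[
Z=\prod_{i\in S_0}T\backslash G\times\prod_{j\in S\setminus S_0}\langle t\rangle\backslash G\times\prod_{j\notin S}G .
\]
The projection $\kappa\colon\Omega/\T\to Z$ is an affine bundle with fibre $(\mathfrak a/\R\log|t|)^{S_0}$. Put $\mathcal C=R(\kappa\varpi)_*E_V$. We prove two claims:
\begin{enumerate}
\item[(i)] the natural map $\kappa^{-1}\mathcal C\to R\varpi_*E_V$ is a quasi-isomorphism;
\item[(ii)] the fibres of the topological submersion $f\colon W/\T\to Z$ are contractible.
\end{enumerate}
By (i), $H^q(W,E_V)=H^q(W/\T,f^{-1}\mathcal C)$. For a topological submersion with contractible fibres, the map $\mathcal C\to Rf_*f^{-1}\mathcal C$ is an isomorphism \cite[Proposition 3.3.9]{KS}. So by (ii) this group is $H^q(Z,\mathcal C)=H^q(\Omega,E_V)$, as required.

\smallskip
\emph{Proof of (i).} Over a small polydisc $Z'\subset Z$, a holomorphic section identifies $\Omega$ with $(T/\langle t\rangle)^{S_0}\times Z'$. Let $C$ be a non-empty convex open subset of the fibre of $\kappa$. Its preimage $\widetilde C\subset T^{S_0}$ is a Stein Reinhardt domain. Hence the cohomology over $C\times Z'$ is that of the Koszul complex of the operators $t_i-1$, $i\in S_0$, on $\OO(\widetilde C\times Z')\otimes V$. Here $t_i$ denotes $t$ acting in the $i$-th factor.

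The $t_i$ are simultaneously diagonalizable on $V$, with algebraic eigenvalues. We may thus replace $V$ by a line on which $t_i$ acts by $c_i$. Expand functions in Laurent series, indexed by characters $(\eta_i)$ of $T^{S_0}$. Then $t_i-1$ multiplies the coefficients by $c_i\eta_i(t)^{-1}-1$.

By Lemma \ref{lem:dc}, this factor vanishes for at most one $\eta_i$. On the remaining terms $t_i-1$ is invertible, because multipliers of polynomial growth preserve convergence on an open Reinhardt domain. So the Koszul complex is quasi-isomorphic to its summand on which all these factors vanish. That summand involves at most one monomial and does not depend on $C$. This proves (i).

\smallskip
\emph{Proof of (ii).} Fix a point of $Z$, and fix representatives $g_j$ of its components for $j\notin S_0$. Let $\Xi'\subset\Xi$ be the subset on which the $j$-th block of $\bu$ equals $u(g_j)$ for all $j\notin S_0$. For $i\in S_0$ we have $T_c\backslash Tg_i\cong\mathfrak a$, and $\mathfrak a\to\R^{92}$ is a product with Euclidean fibres. So the fibre of $f$ is the base of a principal $\R^{S_0}$-bundle whose total space is $\Xi'$ times a Euclidean space. It suffices to show that $\Xi'$ is contractible.

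Let $j\notin S_0$. The variables $\beta(g_j)$ do not occur in $\Phi$ on $\widetilde D$, and neither does $h(g_j)$ if $j\notin S$. If $j\in S$, consider the flow that adds $\rho$ to $r_j$ and to $h(g_j)$, and rotates the $\C$-component of each $\beta_j(g_i)$, $i\in S_0$, through the angle $2\pi\rho$. It rotates $x_j$ through the same angle, so it preserves $\Phi$ and $\Xi$.

These flows commute. Together with the translations in the absent variables, they lift to $\Xi$ all translations of the blocks $j\notin S_0$. Hence $\Xi$ is the product of $\Xi'$ and a Euclidean space. Since $\Xi$ is contractible, so is $\Xi'$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:class}}\label{sec:proof}

\subsection{Equivariant sheaves on $\GG$}

\begin{prp}\label{prp:flat}
Every $\Pi$-equivariant coherent sheaf $\EE$ on $\GG$ is isomorphic to $\OO_\GG\otimes V$ for a representation $V$ of $\Pi$.
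\end{prp}

\begin{proof}
The locus where an equivariant coherent sheaf is not locally free is a proper closed $\Pi$-invariant set. It is empty by (F1). So $\EE$ is a vector bundle, and every invariant coherent subsheaf is a subbundle.

Since $\GG$ is Stein, equivariant extensions of $\OO_\GG\otimes V''$ by $\OO_\GG\otimes V'$ are classified by $H^1(\Pi,\OO(\GG)\otimes\Hom(V'',V'))$. This group vanishes by Proposition \ref{prp:L}(b) and (c). By induction on the rank, we may assume that $\EE\neq0$ has no invariant subsheaves other than $0$ and $\EE$.

\smallskip
\emph{Step 1: $\EE$ is polystable.} Let $\mathcal L$ be the set of subgroups of $\Pi$ commensurable with $\Gamma_1^4$. Fix a left-invariant Hermitian metric on $\GG$. It is balanced because $\GG$ is unimodular, and it descends to the compact manifolds $\Lambda\backslash\GG$ for $\Lambda\in\mathcal L$. We divide slopes on these manifolds by the volume. They are then unchanged by finite coverings and by translation by $\Pi$.

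On each $\Lambda\backslash\GG$, the bundle $\EE$ has a unique maximal destabilizing subsheaf \cite{Bru}. By uniqueness, it does not change when we pass to a normal subgroup of finite index. So it is independent of $\Lambda$, and hence $\Pi$-invariant. Therefore $\EE$ is semistable for every $\Lambda$. Let $\mu$ be its slope.

Among the non-zero saturated subsheaves of slope $\mu$ that are invariant under some member of $\mathcal L$, choose one, $\mathcal S$, of least rank. Each translate $\gamma\mathcal S$, $\gamma\in\Pi$, is stable for every member of $\mathcal L$ that preserves it. Choose a maximal family of translates for which $\bigoplus_l\gamma_l\mathcal S\to\EE$ is injective, and let $\EE'$ be the saturation of the image.

The sheaf $\EE/\EE'$ is zero or semistable of slope $\mu$. So each map $\gamma\mathcal S\to\EE/\EE'$ is zero or injective, and by maximality it is zero. Thus $\EE'$ is the smallest saturated subsheaf containing all translates of $\mathcal S$. It is invariant, so $\EE'=\EE$. Comparing degrees shows that $\bigoplus_l\gamma_l\mathcal S\to\EE$ is bijective outside codimension two. Both sheaves are reflexive, so it is an isomorphism.

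\smallskip
\emph{Step 2: $\EE$ is homogeneous.} By the theorem of Li and Yau \cite{LY}, a polystable bundle on a compact Gauduchon manifold has a Hermite--Einstein metric. Any two such metrics have the same Chern connection and differ by a parallel automorphism \cite[Chapter 2]{LT}. Take such a metric on $\EE$ over some $\Lambda\backslash\GG$, with connection $\nabla$. Its translate by $\gamma\in\Pi$ is Hermite--Einstein on a common finite covering. Hence $\gamma$ preserves $\nabla$, and it acts as a unitary map composed with a parallel automorphism.

Let $H$ be the group of unitary automorphisms of $\EE$ that preserve $\nabla$ and cover a left translation of $\GG$. They are holomorphic. The group $H$ is a closed subgroup of the isometry group of the unitary frame bundle, with the metric defined by $\nabla$. So $H$ is a Lie group and $H\to\GG$ is proper. Its image contains $\Pi$ and is therefore all of $\GG$. Since $\GG$ is semisimple and simply connected, there is a smooth homomorphic section $\varsigma\colon\GG\to H$.

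The parallel endomorphisms of $\EE$ form a finite-dimensional $C^*$-algebra $\mathcal B$. Its group of $*$-automorphisms is compact, so conjugation by $\varsigma(\GG)$ acts trivially on $\mathcal B$. Each $\gamma\in\Pi$ acts on $\EE$ as $\varsigma(\gamma)b_\gamma$ with $b_\gamma\in\mathcal B$.

\smallskip
\emph{Step 3: $\EE$ is flat.} Trivialize $\EE$ smoothly by $\varsigma$. Its Dolbeault operator becomes $\overline\partial+\alpha$, where $\alpha$ is a left-invariant matrix-valued $(0,1)$-form. Integrability is the Maurer--Cartan equation for $\alpha$. So $\alpha=\tau^{-1}d\tau$ for an antiholomorphic representation $\tau$ of $\GG$.

The sections $g\mapsto\tau(g)^{-1}v$ are holomorphic. They form a $\varsigma(\GG)$-stable space $V$ that trivializes $\EE$. The elements of $\mathcal B$ are constant matrices commuting with $\alpha$, so they also preserve $V$. Hence $V$ is $\Pi$-stable, and $\EE\cong\OO_\GG\otimes V$.
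\end{proof}

\subsection{End of the proof}
By Propositions \ref{prp:refl} and \ref{prp:flat}, every reflexive sheaf on $X$ is isomorphic to some $E_V$. This applies in particular to every holomorphic vector bundle. By Propositions \ref{prp:comp} and \ref{prp:L},
\[
H^q(X,E_V)=0\quad(q\ge1),\qquad H^0(X,E_V)=(\OO(\GG)\otimes V)^\Pi .
\]
Since $\Pi$ is dense in $\GG$, we get $\OO(X)=\C$. So $X$ is connected and not Stein. It is not compact, because it maps onto $L$. This proves Theorem \ref{thm:main}.

The left-invariant holomorphic vector fields of $\GG$ trivialize the tangent bundle of $X$, and $\dim X=\dim\GG$. If $V$ is holomorphic, the invariant sections $g\mapsto gv$ trivialize $E_V$. Hence every vector bundle on $X$ is isomorphic to $E_V$ for an antiholomorphic $V$.

By density, every invariant section of $\OO_\GG\otimes V$ has the form $g\mapsto gv$. When $V$ is antiholomorphic, such a section is holomorphic only if $v\in V^\GG$. Thus $\Hom(E_V,E_{V'})=\Hom_\GG(V,V')$ for antiholomorphic $V$ and $V'$. This proves Theorem \ref{thm:class}. \qed

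\end{document}
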